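\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Sc}{{\rm R}}
\newcommand{\Sb}{\bar{\rm R}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cP}{\mathcal P}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\na}{\nabla}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

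\begin{document}
\title[$L^2$ curvature estimates on time slices]{Scalar curvature controls the full curvature in $L^2$ on every time slice of a closed Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for a closed solution to the Ricci flow on a finite time interval and in any dimension, $\int|\Rm|^2\le C\int(1+\Sc^2)$ holds at each time. No curvature assumption is made, and the estimate is local in space. It yields localised weighted integral estimates of the kind which Liu and Simon proved for four dimensional and K\"ahler solutions, now in all dimensions and with the critical exponent $p=2$ for the scalar curvature in place of $p>2$.
\end{abstract}
\maketitle

\section{Introduction}

We compare the spatial $L^2$ norms of the Riemannian curvature tensor and of the scalar curvature along Hamilton's Ricci flow $\partial_tg=-2\Ric$ \cite{Ham}. Liu and Simon \cite{LS}, building on \cite{Sim}, proved localised weighted integral estimates for four dimensional solutions and for closed K\"ahler solutions. In four dimensions these bound $\int|\Rm|^2$ provided that $\sup_t\int|\Sc|^p<\infty$ for some $p>2$. For K\"ahler solutions, Chern forms give them the stronger inequality $\int|\Rm|^2\le\int\Sc^2+C$ at each time. We show that an inequality of this second type holds for all closed solutions.

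We use two settings.

\medskip\noindent({\bf A}): $(M^n,g(t))_{t\in[0,T)}$, $T<\infty$, is a smooth solution on a closed manifold, scaled so that $\Sc\ge-1$. The set $N\subseteq M$ is a compact $n$-dimensional submanifold with smooth, possibly empty, boundary, and $|\Rm|$ is bounded on $\Omega\times[0,T)$ for some neighbourhood $\Omega$ of $\partial N$.

\medskip\noindent({\bf B}): $(M^n,g(t))_{t\in[-r^2,0]}$ is a smooth solution on a closed manifold whose pointed Nash entropy satisfies $\cN_{x,t}(\tau)\ge-Y$ whenever it is defined.

\medskip
Setting ({\bf A}) is that of \cite{LS} for closed $M$. For $N=M$ it is no restriction. By Perelman's monotonicity formula \cite{Per}, a solution as in ({\bf A}) satisfies ({\bf B}) on every compact time interval, with $Y$ depending only on $g(0)$ and $T$.

\begin{thm}\label{main1}
Assume {\rm({\bf A})}, with $n$ arbitrary, and let $E(t):=1+\int_N\Sc^2\,dV_{g(t)}$. There is a constant $\hat c=\hat c(N,g(0),T,\Omega,g|_\Omega)$ such that the following hold.

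i) For all $t\in[0,T)$,
\[
\int_N|\Rm|^2\,dV_{g(t)}\le\hat c\,E(t).
\]

ii) For all $\alpha\in(0,1]$ and $0\le r<s<{\rm V}\le T$,
\begin{multline*}
\int_r^s\!\!\int_N\frac1{({\rm V}-t)^{1-\alpha}}\,\frac{|\Ric|^4}{(\Sc+2)^2}\,dV_{g(t)}dt\\
\le\hat c\,({\rm V}-r)^\alpha E(r)+\hat c\int_r^s\frac{\log\big(2+({\rm V}-t)^{-1}\big)}{({\rm V}-t)^{1-\alpha}}\,E(t)\,dt .
\end{multline*}

iii) Let $2\le q<4p/(p+2)$. If $\int_N|\Sc|^p\,dV_{g(t)}\le C_*$ at some time $t$, then $\int_N|\Ric|^q\,dV_{g(t)}\le C(\hat c,p,q,C_*)$ at that time.
\end{thm}

\begin{rem}
By i), $\int_N|\Rm|^2$ stays bounded along a sequence of times if and only if $\int_N\Sc^2$ does. The space-time integrand in \cite[Theorem 1.1]{LS} is that of ii) with $\Sc+2$ replaced by the larger quantity $\Sc+2{\rm V}({\rm V}-t)^{\alpha-1}$, where ${\rm V}\ge1$. It is estimated there in terms of $\int_N|\Sc|^{2+12\alpha}$. The right hand side of ii) is bounded, for every $\alpha>0$, as soon as $\int_N\Sc^2$ is. For $p=2+12\alpha$, part iii) allows all $q<2+\frac{6\alpha}{1+3\alpha}$ on each time slice, whereas \cite[Theorem 1.5]{LS} is a space-time estimate with exponent $2+\alpha^3$.

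We do need $M$ to be closed, which the four dimensional results of \cite{LS} do not, and our constants are not explicit.
\end{rem}

The role played in \cite{LS} by the Gauss--Bonnet formula and by Chern forms is taken over by the following local estimate, which is our main result. Let $r_{\Rm}(x,t)$ be the supremum of those $h$ for which $|\Rm|\le h^{-2}$ on $B_{g(t)}(x,h)$ at all times in $[t-h^2,t+h^2]$ at which the solution is defined.

\begin{thm}\label{main2}
Assume {\rm({\bf B})}. For every measurable $U\subseteq M$ we have, at time $0$,
\[
\int_U|\Rm|^2\,dV+\sup_{h>0}h^{-4}\,\Vol\big(U\cap\{r_{\Rm}\le h\}\big)\le C(n,Y)\int_{B_{g(0)}(U,r)}(\Sc^2+r^{-4})\,dV .
\]
\end{thm}

\begin{rem}
There is no such estimate for $\int|\Rm|^q$ with $q>2$. This is seen from Ricci flat metrics on a K3 surface degenerating to $T^4/\mathbb Z_2$, and from their products with tori.
\end{rem}

For pointwise bounded scalar curvature, an $L^2$ bound for $\Rm$ was proved for $n=4$ by Simon \cite{Sim} and Bamler--Zhang \cite{BZ}, and recently for $n\le7$ by Huang--Zhang \cite{HZ}. The latter authors ask whether it holds in all dimensions, where Bamler's $L^{2-\ep}$ bound \cite{B0} was known. Theorem \ref{main2} contains a positive answer. According to the preprints \cite{O1,O2}, bounded scalar curvature excludes singularities for $n=4$ but not for large $n$. Without curvature assumptions, a uniform $L^1$ bound on time slices is due to Fang--Li \cite{FL2} for $n=4$ and to Li \cite{Li} in general. The static model for Theorem \ref{main2} is the $L^2$ estimate of Jiang--Naber \cite{JN} under two-sided Ricci bounds.

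Theorem \ref{main1} is deduced from Theorem \ref{main2} in Section 2. The proof of Theorem \ref{main2} uses Bamler's structure theory \cite{B1,B2,B3}, and follows the general plan of \cite{JN} and of Cheeger--Jiang--Naber \cite{CJN}. Scales at which the solution is not almost Ricci flat are paid for by $\int\Sc^2$. Among the other scales, the critical ones are the \emph{necks}, where the solution is close to $\R^{n-4}\times\R^4/\Gamma$ (Section 3). We need two estimates on necks.

The first (Section 4) is a Hessian decay estimate for solutions of the heat equation, with an error linear in the drop $\cE$ of the entropy. An estimate of this form with error $\sqrt\cE$ is in \cite{FL2}.

The second (Section 5) bounds the scale invariant curvature by $\sqrt\cE+\rho$, where $\rho$ is the scale invariant size of the scalar curvature. The equation $(\partial_t-\Delta)\Sc=2|\Ric|^2$ by itself only gives $\sqrt\rho$, and the endpoint $p=2$ requires the full first power. We obtain it from the sharp decay of the Weyl tensor on a well chosen four dimensional slice.

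Section 6 contains the covering argument.

\section{Weighted integral estimates in any dimension}

\begin{proof}[Proof of Theorem \ref{main1}, assuming Theorem \ref{main2}]
All curvature quantities are bounded for $t\le T/2$, and $\Vol_{g(t)}(M)$ is bounded since $\Sc\ge-1$. The metrics $g(t)$ are uniformly equivalent on $\Omega$. Hence there is $r_0>0$ with $r_0^2\le T/2$ and $B_{g(t)}(N,r_0)\subseteq N\cup\Omega$ for all $t$. Theorem \ref{main2} on $[t-r_0^2,t]$ gives i).

Following \cite{Sim}, let $F:=|\Ric|^2/(\Sc+2)$. With $\square:=\partial_t-\Delta$ we have
\begin{equation}\label{F}
\square F=-\frac{2|(\Sc+2)\na\Ric-\na\Sc\otimes\Ric|^2}{(\Sc+2)^3}+\frac{4\Rm(\Ric,\Ric)}{\Sc+2}-2F^2\le4|\Rm|F-2F^2 .
\end{equation}
Let $h=\min(r_{\Rm}(x,t),r_0)$. On the backward parabolic ball of radius $h$ at $(x,t)$, take a cutoff function $\eta$ with $\eta(x,t)=1$ and $|\na\eta|^2/\eta+\square\eta\le Ch^{-2}$. At a maximum of $\eta F$, inequality \eqref{F} gives $\eta F\le Ch^{-2}$. So $F(x,t)\le Ch^{-2}$, and Theorem \ref{main2} yields
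\[
\Vol_{g(t)}(N\cap\{F>\beta\})\le\hat cE(t)\beta^{-2}\quad\text{for all }\beta>0.
\]
Consequently
\begin{equation}\label{weak}
\beta\int_N(F-\beta)_+\le\hat cE(t),\qquad\int_{N\cap\{F\le\beta\}}F^2\le\hat cE(t)\log(2+\beta),
\end{equation}
and $\int_NF^m\le C(m)\hat cE(t)$ for $0<m<2$. Part iii) now follows from H\"older's inequality, since $|\Ric|^q=F^{q/2}(\Sc+2)^{q/2}$ and $pq/(2p-q)<2$.

For ii) take $\beta=({\rm V}-t)^{-1}$, which increases with $t$. By Shi's estimates $|\na F|$ is bounded on $\partial N$. So \eqref{F}, the bound $\Sc\ge-1$ and i) give
\[
\frac d{dt}\int_N(F-\beta)_+\le\hat c+\int_{N\cap\{F>\beta\}}\big((4|\Rm|+1)F-2F^2\big)\le\hat cE(t)-\int_{N\cap\{F>\beta\}}F^2 .
\]
Multiply by $({\rm V}-t)^{\alpha-1}$, whose logarithmic derivative is at most $\beta$. Integrating from $r$ to $s$ and using \eqref{weak} gives ii).
\end{proof}

\section{Almost Ricci flat scales and necks}

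From now on we assume ({\bf B}), with $M$ connected. Taking a product with a flat torus, we may assume that $k:=n-4\ge1$. We scale so that the time interval is $[-n-1,0]$, which frees the letter $r$. By the maximum principle, $\Sb:=\Sc+2\ge1$ for $t\ge-1$.

Constants $c,C$ depend on $n$, $Y$ and on parameters fixed earlier. Points for which no time is given lie at time $0$. We write $\tau=-t$ and $\si:=\min(r_{\Rm},\frac1{10})$. Under parabolic rescaling, $\si$ is scaled as a length and $\Sb$ as a curvature.

\subsection*{Known estimates}
Let $d\nu_{x;t}=K_x\,dV_{g(t)}=(4\pi\tau)^{-n/2}e^{-f_x}dV_{g(t)}$ be the conjugate heat kernel measure based at $(x,0)$. Let $\cN_x(\tau)=\int f_x\,d\nu_{x;t}-\frac n2$ and $S_x=\Ric+\na^2f_x-g/2\tau$. The following facts hold for all base times.

\smallskip\noindent{\bf (F1)} (\cite{Per}, \cite[\S5]{B1}) The function $\cN_x\le0$ is non-increasing. Perelman's entropy $\mathcal W_x=(\tau\cN_x)'$ satisfies $\mathcal W_x'=-2\tau\int|S_x|^2d\nu_x$. It follows that $\tau\int(|\na f_x|^2+\Sc)\,d\nu_x\le\frac n2$ and
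\[
\int_{\tau_1}^{\tau_2}\tau\!\int|S_x|^2\,d\nu_x\,d\tau\le C(\tau_2/\tau_1)\,\big(\cN_x(\tau_1)-\cN_x(2\tau_2)\big).
\]

\noindent{\bf (F2)} (\cite{HN}) The measure $\nu=\nu_{x;t}$ satisfies the Poincar\'e inequality with constant $2\tau$ and the logarithmic Sobolev inequality with constant $4\tau$. By Jensen's inequality, the latter gives
\[
\log\frac1{\nu(\{\varphi\ne0\})}\int\varphi^2\,d\nu\le4\tau\int|\na\varphi|^2\,d\nu .
\]

\noindent{\bf (F3)} (\cite[\S\S3, 7]{B1}) For each $t$ there is a point $z$, a \emph{centre} of $\nu_{x;t}$, such that $K_x(\cdot,t)\le C\tau^{-n/2}e^{-d_t(z,\cdot)^2/9\tau}$ and $\nu_{x;t}(\{d_t(z,\cdot)\ge D\})\le Ce^{-D^2/9\tau}$ for all $D$.

\smallskip\noindent{\bf (F4)} A \emph{heat solution}, that is a solution of $\square u=0$, satisfies $\square|\na u|^2=-2|\na^2u|^2$ and $\square|\na u|\le0$. The heat propagator $P$ from time $s$ to time $t$ satisfies F.-Y.~Wang's Harnack inequality (see \cite{KS}):
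\[
(P\varphi)^2(x)\le P(\varphi^2)(x')\exp\big(d_t(x,x')^2/2(t-s)\big).
\]

\noindent{\bf (F5)} (\cite[\S\S6, 10]{B1}) For each $D$ there is $\ep>0$ such that $\cN_x(r^2)\ge-\ep$ implies $r_{\Rm}(x)\ge Dr$. Conversely, $\cN_x(r^2)\to0$ uniformly as $r/\si(x)\to0$. For $r\le\si(x)$, the ball $B(x,r)$ has volume at least $cr^n$.

\smallskip\noindent{\bf (F6)} (\cite[\S9]{B1}, \cite{FL1}) The Wasserstein distance $W_1(\nu_{x;t},\nu_{x';t})$ is non-decreasing in $t$, and
\[
d^*(x,x'):=\inf\big(\{r\in(0,1):W_1(\nu_{x;-r^2},\nu_{x';-r^2})\le r\}\cup\{1\}\big)
\]
is a metric on $M$ with $d^*\le d_{g(0)}$. For $r\le\frac12$, a ball $B^*(x,r)$ of this metric has $g(0)$-volume at most $Cr^n$, and is covered by $C$ such balls of radius $r/2$. We refer to the last property as doubling.

\smallskip
We record one consequence. Let $-D\le t<0$ and $W_1(\nu_{x;t},\nu_{x';t})\le D$. If $u$ is a heat solution on $[t-D^{-1},0]$ with $0\le u\le D$, then
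\begin{equation}\label{transfer}
u(x,0)\ge D^{-1}\quad\Longrightarrow\quad u(x',0)\ge c(D).
\end{equation}
Indeed, by (F3) we have $u(\cdot,t)\ge1/2D$ at some point at bounded distance from a centre of $\nu_{x;t}$. By (F4), $u(\cdot,t)\ge c(D)$ on a ball which carries half of $\nu_{x';t}$.

We will replace $\tau f_x$ by a heat solution, a device used in \cite{HJ}.

\begin{lem}\label{replace}
Let $p$ be the heat solution with $p=\tau f_x$ at time $t_1<0$, and let $Q:=\tau\Ric+\na^2p-\frac12g$. Then $Q$ solves the Lichnerowicz heat equation, and for $t_1<t<0$
\[
\int|\na(p-\tau f_x)|^2d\nu_{x;t}+2\int_{t_1}^t\!\!\int|Q|^2d\nu_x\,dt'=2\int_{t_1}^t\!\!\int\tau^2|S_x|^2d\nu_x\,dt'.
\]
\end{lem}

\begin{proof}
The first claim holds because $\Ric$ and $\na^2p$ solve that equation and $\partial_tg=-2\Ric$. Write $f=f_x$, $S=S_x$, $v=p-\tau f$ and $w=\tau(2\Delta f-|\na f|^2+\Sc)+f-n$. The conjugate heat equation gives $\square v=w+\frac n2$, and the Bianchi identity gives $\na w=2\tau(\dv S-S(\na f))$. Therefore
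\[
\frac d{dt}\int|\na v|^2d\nu_x=-2\int\big(|\na^2v|^2+2\tau\langle S,\na^2v\rangle\big)d\nu_x=2\int\big(\tau^2|S|^2-|Q|^2\big)d\nu_x,
\]
since $Q=\na^2v+\tau S$.
\end{proof}

\subsection*{Limits}
We measure the scalar curvature at scale $r$ by
\[
\rho(x,r):=r^2\inf_{B^*(x,r)}\Sb(\cdot,0)\ \ge r^2 .
\]
Smallness of $\rho$ makes the solution almost Ricci flat, because
\begin{equation}\label{Rid}
\Sb(x,0)=\int\Sb\,d\nu_{x;t}+2\int_t^0\!\!\int|\Ric|^2d\nu_x\,dt'.
\end{equation}
Let $X_\Gamma:=\R^k\times\R^4/\Gamma$, where $\Gamma\subset O(4)$ is nontrivial, acts freely on $S^3$ and has order at most $e^Y$. We call $\R^k\times\{0\}$ the \emph{axis}, and write $z$ for the projection to $\R^k$.

The next statement is a form of Bamler's compactness theorem. Appendix A explains how it follows from \cite{B2,B3}. It also holds with any final time in $[-\frac12,0]$ in place of $0$.

\begin{prop}\label{compact}
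Consider a sequence of solutions with $\rho(x_i,r_i)\to0$, rescaled so that $r_i=1$. After passing to a subsequence, the following hold.

(a) There is a proper metric space $X$, the completion of a connected Ricci flat manifold $\cR$, such that $X\setminus\cR$ has Minkowski dimension at most $k$. The solutions converge smoothly to the static solution on compact subsets of $\cR\times(-\infty,0]$. For $t<0$ the distance functions converge on $\cR$.

(b) Any sequence $y_i$ with $d^*(x_i,y_i)$ bounded subconverges to some $y\in X$. This means that $K_{y_i}$ converges to the heat kernel of $X$ based at $y$, smoothly on $\cR\times(-\infty,0)$ and without loss of mass. Every $y\in X$ is such a limit, and for $y\in\cR$ this is convergence in the sense of (a). The quantities $\cN$, $W_1$ and $d^*$ converge, and the limit of $d^*$ is a metric which is at most $d_X$. We have $\si(y_i)\to0$ if and only if $y\notin\cR$. If $X=\R^n$, then $\si(y_i)\to\infty$. If $X=X_\Gamma$, then $\liminf\si(y_i)\ge c\,d_X(y,\text{axis})$.

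(c) Suppose that $X\ne\R^n$ and that $\cN_y$ is constant for some $y\in X$. Then $X=\R^m\times C(Z)$ with $m\le k$, and the set of all such $y$ is $\R^m\times\{\text{vertex}\}$. It consists of singular points of equal entropy, and $d^*=d_X$ on it. If $m=k$, then $X=X_\Gamma$.

(d) If $\cR$ carries $k+1$ independent parallel gradient vector fields, then $X=\R^n$.
\end{prop}

Two arguments by contradiction, using that $\cR$ is dense and that it is connected, give the following.

\begin{lem}\label{regular}
There are $c_*\in(0,\frac12)$, $\de_*>0$ and $C$ such that, if $\rho(y,r)\le\de_*$, then $B^*(y,r)$ contains a point with $\si\ge c_*r$, and any two points of $B^*(y,r)$ with $\si\ge c_*r/2$ have $g(0)$-distance at most $Cr$.
\end{lem}

\begin{defn}
The pair $(y,r)$ is a \emph{$\de$-neck} (of level $\theta$) if $\rho(y,r)\le\de^4$ and there is a map $\iota:\{a\in\R^k:|a|\le\de^{-1}\}\to M$ with $d^*(\iota(0),y)\le3r$ such that, for all $a,a'$ and all $\tau\in[\de^2r^2,\de^{-2}r^2]$,
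\[
\big|d^*(\iota(a),\iota(a'))-r|a-a'|\big|\le\de r,\qquad\si(\iota(a))\le\de^2r,\qquad|\cN_{\iota(a)}(\tau)-\theta|\le\de .
\]
\end{defn}

By Proposition \ref{compact}, a sequence of $\de_i$-necks with $\de_i\to0$ subconverges to some $X_\Gamma$, and the maps $\iota$ converge to an isometry onto the axis. We measure the drop of the entropy at one point, and along the axis, by
\begin{align*}
e_\ga(x,r)&:=\cN_x(\ga^2r^2)-\cN_x(\ga^{-2}r^2),\\
\cE_\ga(y,r)&:=\sup\Big\{\inf_{x\in B^*(x',\ga r)}e_\ga(x,r)\ :\ x'\in B^*(y,r/\ga),\ \si(x')\le\ga^2r\Big\}.
\end{align*}
Along a sequence of $\ga$-necks with $\ga\to0$, each point of the axis is thus a limit of points $x$ for which $e_\ga(x,r)$ exceeds $\cE_\ga(y,r)$ by as little as we please.

\section{Hessian estimates for heat solutions on necks}

Let $u=(u^1,\dots,u^k)$ consist of heat solutions with $|\na u^a|\le1$. Put
\[
G(y,r):=\Big(\int\langle\na u^a,\na u^b\rangle\,d\nu_{y;-r^2}\Big)_{a,b},\qquad H(y,r):=\int_{-r^2}^{-r^2/4}\!\!\int|\na^2u|^2\,d\nu_y\,dt .
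\]
By (F4), in the operator norm,
\begin{equation}\label{GH}
|G(y,r)-G(y,r/2)|\le\operatorname{tr}G(y,r)-\operatorname{tr}G(y,r/2)=2H(y,r).
\end{equation}
If $u$ is defined on $[-r^2,0]$ and $d^*(x,x')<r$, then $|u^a(x)-u^a(x')|\le d^*(x,x')$. We call $u$ a \emph{coordinate map} for $(y,r)$ if $|G(y,r)-I|\le\frac12$.

Suppose that necks $(y,1)$ converge to $X_\Gamma$ and carry coordinate maps defined on time intervals of length tending to infinity. A limit of $u-u(y)$ lifts to an ancient heat solution with bounded gradient on $\R^n\setminus\R^k$. It extends across $\R^k$, so it is affine, and it is $\Gamma$-invariant. Hence, up to constants,
\begin{equation}\label{ulimit}
u\to Bz\quad\text{with}\quad|BB^T-I|\le\tfrac12 .
\end{equation}
By (F3), this convergence also holds along convergent sequences of points at time $0$.

\begin{lem}\label{neckgeom}
There is $C_1=C_1(n,Y)\ge1$ such that, for every $D\ge2$, the following hold on a $\de$-neck $(y,r)$ with $\de$ sufficiently small.

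(i) Each $x\in B^*(y,Dr)$ is within $d^*$-distance $C_1\si(x)+r/D$ of the image of $\iota$.

(ii) Let $u$ be a coordinate map for $(y,r)$ defined on $[-D'r^2,0]$, where $D'=D'(D)$ is large. Then for $x,x'\in B^*(y,Dr)$,
\[
d^*(x,x')\le C_1\big(|u(x)-u(x')|+\si(x)+\si(x')\big)+r/D .
\]

(iii) There is a map $u$ as above, defined on $[-4D^2r^2,0]$, with $|G(y',r')-I|\le1/D$ for all $y'\in B^*(y,r)$ and $r/2\le r'\le Dr$.
\end{lem}

\begin{proof}
We argue by contradiction and pass to a limit $X_\Gamma$, with $r=1$. Parts (i) and (ii) then follow from Proposition \ref{compact}(b) and \eqref{ulimit}. For (iii), use the convergence of distances and McShane's extension to find functions with $|\na u^a|\le1$ at time $-4D^2$ which converge to $z^a$ on $\cR$. By (F3), the heat solutions with these initial values converge to $z^a$. Their gradients are bounded by one, so $G(y',r')\to I$ for all convergent sequences $y'$, $r'$ in the stated range.
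\end{proof}

\begin{prop}\label{hessian}
There is a power of two $L=L(n,Y)$ such that the following holds for all sufficiently small $\ga$. If $(y,r)$ is a $\ga$-neck and $u$ is a coordinate map for $(y,r)$ defined on $[-\ga^{-2}r^2,0]$, then
\[
H(y,r)\le\tfrac12H(y,Lr)+\ga^{-1}\big(e_\ga(y,r)+\cE_\ga(y,r)\big).
\]
\end{prop}

\begin{proof}
Fix a large $L$, and suppose that there are counterexamples with $\ga\to0$, scaled so that $r=1$. In this proof $C$ is independent of $L$, and $C_L$ is not. All estimates are meant for late terms of the sequence. Write $H=H(y,1)\le k/2$. Then $H(y,L)\le2H$ and $e_\ga(y,1)+\cE_\ga(y,1)=o(H)$.

The solutions converge to some $X_\Gamma$, and $x_0:=y$ converges to a point of the axis, which we take as the origin. We assume $u(y)=0$. Then $u\to Bz$, and $H\to0$ by \eqref{GH}.

Fix unit vectors $a_1,\dots,a_m\in\R^k$ with the following property: for every $\xi\in\R^k$, those $a_j$ with $\langle a_j,\xi\rangle\ge|\xi|/2$ span $\R^k$. Choose $x_j\to a_j$ with $e_\ga(x_j,1)=o(H)$, and write $K_j,\nu_j,f_j$ for the objects based at $x_j$. Let $p_j,Q_j$ be given by Lemma \ref{replace} with $t_1=-L^2$. By (F1), for $0\le j\le m$,
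\begin{equation}\label{small}
\sup_{-L^2\le t\le-1/4}\int|\na(p_j-\tau f_j)|^2d\nu_{j;t}+\int_{-L^2}^{-1/4}\!\!\int|Q_j|^2d\nu_j\,dt=o(H).
\end{equation}
The heat solutions $\ell_j:=p_0-p_j$ satisfy $\na^2\ell_j=Q_0-Q_j$ and $\na\ell_j\to a_j/2$.

\smallskip\emph{Step 1: there are $c_j\in\R^k$ with $c_j\to\frac12(B^T)^{-1}a_j$ and}
\begin{equation}\label{approx}
\sup_{-1\le t\le-1/4}\int|\na(\ell_j-c_j\cdot u)|^2d\nu_{0;t}+\int_{-1}^{-1/4}\!\!\int|\na^2(\ell_j-c_j\cdot u)|^2d\nu_0\,dt\le CL^{-2}H .
\end{equation}

The measures $\nu_j$ are not mutually comparable, so we first find one which they all dominate. Let $x^*$ converge to a point of $\{0\}\times S^3/\Gamma$, and let $\nu^*$ be based at $(x^*,-1)$. Let $w$ be a positive heat solution on $(-2,0]$. The local parabolic Harnack inequality near $x^*$ gives
\[
w(x^*,-1)\le C\inf_{B(x^*,c)}w(\cdot,-\tfrac12)\le C\int w\,d\nu_{j;-1/2}=Cw(x_j,0).
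\]
Applied to heat kernels, this shows that $\nu^*_t\le C\nu_{j;t}$ for $t\le-2$ and all $j$. Thus
\begin{equation}\label{star}
\int_{-L^2}^{-L^2/4}\!\!\int\Big(|\na^2u|^2+\sum_j|\na^2\ell_j|^2\Big)d\nu^*dt\le CH .
\end{equation}
Pick $t^*\in[-L^2,-\frac34L^2]$ at which the inner integral is at most $CH$. Choose $c_j$ so that the gradient of $\psi:=H^{-1/2}(\ell_j-c_j\cdot u)$ is orthogonal to all $\na u^a$ in $L^2(\nu^*_{t^*})$. By (F1) and (F4), $|c_j|\le C_L$.

We claim that $\|\na\psi\|_{L^2(\nu^*_{t^*})}$ is bounded. Otherwise $V=\na\psi/\|\na\psi\|$ satisfies $\|\na V\|\to0$ along a subsequence, and $|V|\to1$ in $L^2$ by (F2). Then $V$ subconverges to a parallel unit vector field on $\cR$ which is orthogonal to $\R^k$. This is impossible, since $\Gamma$ fixes no unit vector. The claim follows, and with it the stated limit of $c_j$.

By (F3) and (F4),
\begin{equation}\label{growth}
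|\na\psi|^2\le C_L\exp\big(4d_t(\cdot,x^*)^2/L^2\big)\quad\text{for }-L^2/2\le t\le-1 .
\end{equation}
Hence $\psi$ subconverges, up to constants, and the limit lifts to a $\Gamma$-invariant heat solution $\psi_\infty$ on all of $\R^n$. By Tychonoff's uniqueness theorem, its derivatives evolve by convolution with the heat kernel.

By \eqref{star} and Fatou's lemma, there is a time in $[-L^2/2,-L^2/4]$ at which $\int|\na^2\psi_\infty|^2d\nu^*\le CL^{-2}$. The Harnack inequality of (F4) on $\R^n$ then gives
\[
|\na^2\psi_\infty|^2(x,-1)\le CL^{-2}e^{4|x-x^*|^2/L^2}.
\]
By the Gaussian Poincar\'e inequality, $\int|\na\psi_\infty-\bar v|^2d\nu_{0;-1}\le CL^{-2}$, where $\bar v$ is the mean of $\na\psi_\infty$. This mean is $\Gamma$-invariant, so it lies in $\R^k$. After changing $c_j$ by $O(H^{1/2})$ we may therefore assume $\bar v=0$.

For large $L$, \eqref{growth} and (F3) show that $|\na\psi|^2$ is uniformly integrable with respect to $\nu_{0;-1}$. So $\int|\na\psi|^2d\nu_{0;-1}\le CL^{-2}$, and \eqref{approx} follows from the Bochner formula in (F4).

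\smallskip\emph{Step 2: the region where sufficiently many $K_j$ dominate $K_0$.}
Let $J$ run through the index sets for which $(a_j)_{j\in J}$ is a basis, and put
\[
\underline K:=\sum_J\min_{j\in J\cup\{0\}}K_j,\qquad\Psi:=(e^{-8}K_0-\underline K)_+ .
\]
For each $J$ we have $|\na^2u|\le C\sum_{j\in J}\big(|Q_0|+|Q_j|+|\na^2(\ell_j-c_j\cdot u)|\big)$. So \eqref{small} and \eqref{approx} give
\begin{equation}\label{part1}
\int_{-1}^{-1/4}\!\!\int|\na^2u|^2\,\underline K\,dV\,dt\le CL^{-2}H+o(H).
\end{equation}

\emph{Step 3: the remaining region.}
A minimum of solutions of the conjugate heat equation is a supersolution, so $\Psi$ is a subsolution. Testing it against $k-|\na u|^2\ge0$, we get
\begin{equation}\label{part2}
2\int_{-1}^{-1/4}\!\!\int|\na^2u|^2\,\Psi\,dV\,dt\le k\int\Psi\,dV_{g(-1/4)} .
\end{equation}
We show that the right hand side is $o(H)$. At time $-\frac14$ let
\[
v_j:=\tfrac14\log(K_j/K_0)-c_j\cdot u,\qquad\varphi_j:=\min(1,e^{2c_j\cdot u})\,\eta(v_j),
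\]
where $\eta=1$ on $(-\infty,-2]$, $\eta=0$ on $[-1,\infty)$, and $\eta$ is linear in between. Since $v_j\to-\frac14$ on $\cR$, we have $\nu_0(\{\varphi_j\ne0\})\to0$.

Where $\eta'(v_j)\ne0$ we have $\min(1,e^{4c_j\cdot u})K_0\le e^8\min(K_0,K_j)$. Moreover,
\[
v_j=(\ell_j-c_j\cdot u)-(p_0-\tau f_0)+(p_j-\tau f_j).
\]
By \eqref{small} and \eqref{approx}, it follows that $\int|\na\varphi_j|^2d\nu_0\le C\int\varphi_j^2d\nu_0+CH$. Now (F2) gives $\int\varphi_j^2d\nu_0=o(H)$.

By the choice of the $a_j$, at every point there is a $J$ with $c_j\cdot u\ge0$ for all $j\in J$. If $v_j\ge-2$ for all $j\in J$, then $\Psi=0$ at this point. Otherwise some $\varphi_j$ equals $1$ there. Hence $\int\Psi\,dV\le\sum_j\int\varphi_j^2d\nu_0=o(H)$.

Since $K_0\le e^8(\underline K+\Psi)$, inequalities \eqref{part1} and \eqref{part2} give $H\le CL^{-2}H+o(H)$. This is a contradiction for large $L$.
\end{proof}

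\section{Curvature estimates on necks}

The function $\si$ is $1$-Lipschitz with respect to $g(0)$. Let $\cC\subset M$ be a maximal set for which the $g(0)$-balls $B(y,\si(y)/100)$ are disjoint. Then the balls $B(y,\si(y)/10)$ cover $M$.

Join $y,y'\in\cC$ by an edge if $B(y,\si(y)/2)$ and $B(y',\si(y')/2)$ meet. In that case $\si(y')\le3\si(y)$. By (F5) and (F6), the degree of this graph is at most some $D_0(n,Y)$. Let $\dist$ be the graph distance, and fix $\Lambda\ge9$ with $\Lambda^2\ge2\cdot3^kD_0$. Put
\[
a(y):=\si(y)^2\sup\big\{|\Rm|(x,t):x\in B(y,\si(y)/10),\ -\si(y)^2/4\le t\le0\big\}\le1 .
\]
We call $y\in\cC$ \emph{dominant} if $a(y')\le\Lambda^{\dist(y,y')}a(y)$ for all $y'\in\cC$.

\begin{prop}\label{curv}
Given $A\ge1$, the following holds for all sufficiently small $\ga$. If $y$ is dominant, $\si(y)\le r\le2A\si(y)$, and $(y,r)$ is a $\ga$-neck, then
\[
a(y)\le\ga^{-1}\big(\cE_\ga(y,r)^{1/2}+\rho(y,\si(y))\big).
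\]
\end{prop}

\begin{proof}
Suppose that there are counterexamples with $\ga\to0$. Write $a=a(y)$ and $\ka=\cE_\ga(y,r)^{1/2}+\rho(y,\si(y))$, so that $0<\ka=o(a)$. Scale so that $\si(y)=1$. The solutions converge to some $X_\Gamma$, and $y$ converges to a regular point.

By dominance, $|\Rm|\le Ca$ on $B(y,\frac12)\times[-\frac1{36},0]$. By linear interior estimates, $|\partial_t\Rm|\le Ca$ on $B(y,\frac1{10})\times[-\frac1{100},0]$. So there is a point $q_1\in B(y,\frac1{10})\times[-\frac14,-c]$ with $|\Rm|(q_1)\ge a/2$. We rescale by a bounded factor so that $q_1$ lies at time $-\frac12$.

\smallskip\emph{Step 1: choice of a four dimensional slice.}
Choose $x_0,\dots,x_k$ with $e_\ga(x_j,r)\le\ka^2$, converging to the origin and to the standard basis vectors of the axis. Choose $y'$ at bounded $d^*$-distance from $y$ with $\Sb(y',0)\le C\ka$. Let $p_j,Q_j$ be given by Lemma \ref{replace} with $t_1=-2$. Put
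\[
\ell=(p_0-p_j)_{j=1}^k,\qquad v=p_0-\tau f_0,\qquad\underline K=\min(K_0,\dots,K_k,K_{y'}).
\]
By (F1), Lemma \ref{replace} and \eqref{Rid}, the measure
\[
d\mu:=\Big(\ka^{-2}\big(|Q_0|^2+|\na^2\ell|^2+|\na v|^2\big)+\ka^{-1}|\Ric|^2\Big)\underline K\,dV\,dt
\]
has bounded mass on $M\times[-1,-\frac14]$. At every point of this set we have, for each $c>0$,
\begin{equation}\label{Kbelow}
K_0\ge c\quad\Longrightarrow\quad\underline K\ge c'(c)\ \text{ and }\ |\na p_j|\le C(c).
\end{equation}
The first bound is \eqref{transfer}, applied to a heat kernel. For the second, note that by (F3) the point is at bounded distance from the centres of the $\nu_j$. Then apply (F4), using that $\int|\na p_j|^2d\nu_{j;-2}\le C$ by (F1).

On compact subsets of $\cR\times(-1,-\frac14)$, interior estimates show that $Q_0$ and $\na^2\ell$ are $O(\ka)$, and that $\Ric$ is $O(\ka^{1/2})$, with all derivatives. Using $\square\Sb=2|\Ric|^2$ and \eqref{Rid}, we also get $\Sc=O(\ka)$ there.

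The Lie derivatives of $g$ along $\na\ell_j$ and along $\tau\partial_t-\na p_0$ are $2\na^2\ell_j$ and $-g-2Q_0$. So near $q_1$ the derivative of $|\Rm|$ along these $k+1$ vector fields is $O(|\Rm|+\ka)$. These fields are uniformly transverse to the fibres of $(\ell,t)$. Hence each fibre over a neighbourhood of $(\ell,t)(q_1)$ of fixed size contains a point $q_2$, near $q_1$, with $|\Rm|(q_2)\ge ca$.

By the weak $(1,1)$ inequality for the parabolic maximal function of $(\ell,t)_*\mu$, this neighbourhood contains a value $(\xi,t_0)$ such that
\begin{equation}\label{maximal}
\mu\big(\{|\ell-\xi|\le h,\ |t-t_0|\le h^2\}\big)\le Ch^{n-2}\quad\text{for all }h>0 .
\end{equation}
We rescale by a factor close to one so that $t_0=-\frac12$. Let $\Sigma$ be the fibre $\{\ell=\xi\}$ at this time, and let $\phi:=2p_0$. Then $\Ric+\na^2\phi-g=2Q_0$ at this time. Where $d\ell$ has full rank, put $b:=|\na^\Sigma\phi|$. On compact subsets of $\cR$, the slice $\Sigma$ converges smoothly to $(\R^4\setminus\{0\})/\Gamma$, and $b\to|x|$.

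\smallskip\emph{Step 2: $\Sigma$ is almost conical down to the scale $\ka^{1/4}$.}
Let $2c_1>0$ be a lower bound for the limit of $K_0$ on the part $\{0<|x|\le1\}$ of the limit slice. Note that $\langle\na\ell_i,\na\ell_j\rangle\to\frac14\de_{ij}$ on $\cR$. Call $q\in\Sigma$ \emph{controlled} if $K_0(q)\ge c_1$ and $|4\langle\na\ell_i,\na\ell_j\rangle(q)-\de_{ij}|\le1/2k$.

Let $q$ be controlled and let $\ka^{1/4}\le h\le\min(\si(q),\frac1{10})$. Since $K_0\le C$, interior estimates give $K_0\ge c_1/2$ on a two-sided parabolic ball of radius $ch$ about $q$. By \eqref{Kbelow} and interior estimates, $|\ell-\xi|\le Ch$ on a ball of comparable size. Its space-time volume is comparable to $h^{n+2}$. So \eqref{maximal} and interior estimates for the Lichnerowicz heat equation give, on a smaller ball,
\begin{equation}\label{pointwise}
|\na^jQ_0|+|\na^{j+2}\ell|\le C(j)\ka h^{-2-j},\qquad|\na^j\Ric|\le C(j)\ka^{1/2}h^{-2-j}.
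\end{equation}

On the same ball, the mean of $|\na f_0|^2\le C(|\na p_0|^2+|\na v|^2)$ is bounded, and $f_0$ has scale invariant derivative bounds. If $h|\na f_0|(q)=\ep$, then $h|\na f_0|\ge\ep/2$ on a parabolic ball of radius $c\ep h$. Thus $\ep^{n+4}\le Ch^2$, that is,
\begin{equation}\label{gradf}
|\na f_0|(q)\le Ch^{-1+2/(n+4)}.
\end{equation}

We claim that there is $c_0>0$ such that, for late terms of the sequence,
\begin{equation}\label{noreg}
\text{no controlled point satisfies }\ \ka^{1/4}\le\si\le c_0b .
\end{equation}
Otherwise there are such points $q$ with $\si(q)/b(q)\to0$. Put $h=\si(q)$. As $b(q)\le C$, we have $h\to0$, and \eqref{pointwise} gives $|\Sc|(q)\le C$. So Proposition \ref{compact} applies at $q$, at scale $h$ and with final time $t_0$. Let $X'$ be the limit and $\cR'$ its regular part.

The bounded functions $K_0$ converge to a solution of the backward heat equation on $\cR'\times(-\infty,0)$. It is positive near the limit of $q$, and hence everywhere by the strong maximum principle. On each compact subset, \eqref{Kbelow} and \eqref{maximal} therefore bound the means of $|Q_0|^2$, $|\na^2\ell|^2$ and $|\Ric|^2$ as before, and so also the mean of $|\na^2\phi|^2$. Here the norms are taken before rescaling by $h$.

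Choose bounded $\beta_j$ such that $\na(\phi-\sum\beta_j\ell_j)$ is tangent to $\Sigma$ at $q$. In the rescaled metric, the heat solutions $\ell_j/h$ and $(\phi-\sum\beta_j\ell_j)/(hb(q))$ have bounded, uniformly independent gradients at $q$. Their Hessians are $O(h/b(q))$, on compact subsets and also near $q$. So $\cR'$ carries $k+1$ independent parallel gradient fields, and $X'=\R^n$. By Proposition \ref{compact}(b) this contradicts $h=\si(q)$, and \eqref{noreg} is proved.

Decrease $c_0$ so that $\si>c_0b$ holds eventually on each compact part of the limit slice. Put $\la:=\Lambda_1\ka^{1/4}$, where $\Lambda_1\ge1/c_0$ is a large constant. For a small fixed $b_1$, follow the integral curves of $-\na^\Sigma\phi/b$ from the compact level set $\{b=b_1\}$ provided by the smooth convergence.

As long as such a curve consists of controlled points with $\si>c_0b$ and $b\ge\la$, estimates \eqref{pointwise} and \eqref{gradf} hold along it with $h=c_0b$. The Hessian of $\phi|_\Sigma$ then differs from the induced metric by at most $C\ka^{1/2}b^{-2}\le C\Lambda_1^{-2}$. So $b$ decreases at a rate of at least $\frac12$. Along the curve, $f_0$ changes by at most $Cb_1^{2/(n+4)}$, and $\langle\na\ell_i,\na\ell_j\rangle$ changes by at most $C\ka/\la\to0$. For small $b_1$, chosen independently of $\Lambda_1$, the points therefore stay controlled. By \eqref{noreg} they also keep $\si>c_0b$. So every curve continues until $b=\la$.

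For a large fixed $b_2$, we obtain a region $\Sigma'\cong(S^3/\Gamma)\times[\la,b_2]$ of $\Sigma$ which contains $q_2$ and on which $b$ is the second coordinate. Its injectivity radius is at least $cb$.

The second fundamental form of $\Sigma'$ is $O(|\na^2\ell|)$. By the Ricci identity, the components of $\Rm$ with a normal index are $O(|\na^3\ell|)$. So the ambient and the intrinsic curvature tensors differ by $O(\ka b^{-3})$, with corresponding bounds for derivatives.

\emph{From here on, all quantities are those of the induced metric on $\Sigma$.} By \eqref{pointwise} and the Gauss equation, $Z:=\Ric+\na^2\phi-g$ satisfies on $\Sigma'$
\begin{equation}\label{slice}
|\na^jZ|\le C(j)\ka b^{-3-j},\quad|\na^j\Ric|\le C(j)\ka^{1/2}b^{-2-j},\quad|\na^j\Rm|\le C(j)b^{-2-j},
\end{equation}
with constants independent of $\Lambda_1$. In particular, for fixed $\beta$,
\begin{equation}\label{lapb}
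|\na b|^2=1+O(\ka^{1/2}b^{-2}),\qquad\Delta b^\beta=\big(\beta(\beta+2)+O(\ka^{1/2}b^{-2})\big)b^{\beta-2}.
\end{equation}
The identities for shrinking solitons hold up to errors involving $Z$:
\begin{equation}\label{soliton}
\begin{gathered}
\dv\Rm=\Rm*\na\phi+O(|\na Z|),\qquad\na\Sc=2\Ric(\na\phi)+O(|\na Z|),\\
\Delta\Rm=\na_{\na\phi}\Rm+2\Rm+\Rm*\Rm+\Rm*Z+O(|\na^2Z|).
\end{gathered}
\end{equation}
We also have $|\Rm(\cdot,\cdot,\cdot,\na\phi)|\le C|\na^3\phi|\le C\ka^{1/2}b^{-3}$. In four dimensions, these components and the Ricci tensor determine $\Rm$, as observed by Munteanu--Wang \cite{MW}. Hence
\begin{equation}\label{MW}
|\Rm|\le C\ka^{1/2}b^{-4}.
\end{equation}

\emph{Step 3: a nonzero limit.}
Let $\mathsf m:=\max_{\Sigma'}b^{13/2}|\Rm|$. Because of $q_2$, we have $\mathsf m\ge ca$. So $\ka=o(\mathsf m)$ and $\la^4=o(\mathsf m)$.

Suppose that the maximum were attained at a level $b=b_*\to0$. By \eqref{slice}, $\mathsf m\le Cb_*^{9/2}$, so $b_*/\la\to\infty$. By \eqref{slice} and \eqref{MW}, the slices rescaled by $b_*^{-1}$ converge to a flat cone without its vertex. By \eqref{soliton}, the normalised curvature tensors converge to a tensor whose lift to $\R^4\setminus\{0\}$ is nonzero, harmonic and bounded by $|x|^{-13/2}$. Expansion in spherical harmonics shows that there is no such tensor. So $b_*$ is bounded away from zero.

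Next consider a point of the limit slice with $|x|\ge b_2-1$, and its approximating points. At time $0$ these have $\si\ge c|x|\ge2$, if $b_2$ is large. They lie in balls $B(y'',\si(y'')/10)$ with $y''\in\cC$ and $\dist(y,y'')\le C\log|x|$. By dominance, $|\Rm|\le Ca|x|^C$ there at time $t_0$.

Hence $\Rm/\mathsf m$ subconverges smoothly. Its limit lifts to a tensor field $\cP\not\equiv0$ of curvature type on $\R^4\setminus\{0\}$, which has polynomial growth at infinity and is $O(|x|^{-13/2})$ at the origin. It satisfies the second Bianchi identity. Its scalar part vanishes, since $\Sc=O(\ka)$ on compact sets. Writing $\Ric_\cP$ for its Ricci part, we get from \eqref{soliton}
\begin{equation}\label{linear}
\Delta\cP-x\cdot\na\cP=2\cP,\qquad\dv\cP=\cP*x,\qquad\Ric_\cP(x,\cdot)=0 .
\end{equation}

\emph{Step 4: the Weyl tensor.}
We use the refined Kato inequality in four dimensions (see \cite{CGH}): a derivative $\na W$ of the Weyl tensor with $\dv W=0$ satisfies $|\na_eW|^2\le\frac35|\na W|^2$ for unit vectors $e$. Its use for obtaining sharp decay rates goes back to Bando--Kasue--Nakajima \cite{BKN}. The inequality is algebraic, so in general $|\na|W||\le\sqrt{3/5}\,|\na W|+C|\dv W|$. This implies
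\[
|\na W|^2-|\na|W||^2\ge\tfrac23\big(|\na|W||-C|\dv W|\big)_+^2 .
\]
Let $\psi:=b^4|W|$. Completing the square, we find that, where $W\ne0$,
\[
\Delta\psi\ge\Big(\Delta b^4-\frac{3|\na b^4|^2}{2b^4}\Big)|W|-Cb^3|\dv W|-b^4|\Delta W| .
\]
By \eqref{lapb}, the two leading terms $24b^2$ in the bracket cancel, and the bracket is $O(\ka^{1/2})$.

On $\{\la\le b\le1\}$ we have $|\Rm|+b|\na\Rm|\le C\mathsf mb^{-13/2}$. For $b\ge2\la$ this follows from elliptic estimates, and for $b\le2\la$ from \eqref{slice}. Also $b^4|\Rm|^2\le C\ka^{1/2}b^{-4}\psi+C\ka$, by \eqref{slice} and \eqref{MW}. With \eqref{soliton}, we obtain
\[
\mathcal L\psi\ge-C\mathsf mb^{-5/2},\qquad\mathcal L:=\Delta+C'\ka^{1/2}b^{-4},
\]
where $C'$ is independent of $\Lambda_1$. Since $\ka^{1/2}=\Lambda_1^{-2}\la^2$, formula \eqref{lapb} shows that for large $\Lambda_1$
\[
\mathcal L\big(b^{-2}-\tfrac12\la b^{-3}\big)\le0,\qquad\mathcal Lb^{-1/2}\le-\tfrac12b^{-5/2}.
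\]
Finally, $\psi\le C\la^2$ at $b=\la$, and $\psi\le\mathsf m$ at $b=1$. The maximum principle, applied to the quotient of $\psi$ and a positive combination of these two barriers, gives $\psi\le C\la^4b^{-2}+C\mathsf mb^{-1/2}$. As $\la^4=o(\mathsf m)$,
\begin{equation}\label{weyl}
\text{the Weyl part of $\cP$ is $O(|x|^{-9/2})$ at the origin.}
\end{equation}

\emph{Step 5: conclusion.}
Suppose that $\cP$ is unbounded at the origin. Separate variables in the first equation of \eqref{linear}. The mode of degree $l$ has indicial roots $l$ and $-2-l$. So there is an integer $2\le j\le6$ such that $\ep^j\cP(\ep x)$ converges, as $\ep\to0$, to a harmonic tensor field $\cP_0\not\equiv0$ which is homogeneous of degree $-j$.

The field $\cP_0$ is divergence free and satisfies the second Bianchi identity. So its Ricci part $h$ is a Codazzi tensor, and $h(x,\cdot)=0$. Therefore
\[
-jh_{ab}=x^c\partial_ch_{ab}=x^c\partial_ah_{cb}=-h_{ab},
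\]
and $h=0$. Thus $\cP_0$ is of Weyl type, and $j\le4$ by \eqref{weyl}.

By the refined Kato inequality, $|\cP_0|^{1/3}$ is subharmonic. But its spherical mean is a positive multiple of $|x|^{-j/3}$, which is strictly superharmonic on $\R^4\setminus\{0\}$ because $0<j/3<2$. This is a contradiction.

So $\cP$ is bounded at the origin, and extends smoothly across it. Integrating the first equation of \eqref{linear} against $\cP e^{-|x|^2/2}$ gives $\cP\equiv0$, which contradicts Step 3.
\end{proof}

\section{Local integral estimates on a time slice}

In this section the radii $r,r',r'',h$ are powers of two, and sums over radii run over such numbers. Constants are chosen in the order
\[
C_0,\quad\eta,\quad\ga_1,\quad\ep\text{ and }A,\quad\ga_2,\quad D,\quad\de,\quad\de'.
\]
They all depend only on $n$ and $Y$. Here $\ga_1$ is small enough for Proposition \ref{hessian}, and $\ga_2$ is small enough for Proposition \ref{curv} with the given $A$. We also require $\ga_1,\ga_2\le1/16C_1$, $A\ge16C_1$ and $D\ge16$.

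Fix $h$. No constant will depend on it. For $y\in\cC$, let $\hat r(y)$ be the power of two in $[A\si(y),2A\si(y))$, and define the weight
\[
\omega(y):=\begin{cases}\si(y)^k\min\big(1,\cE_{\ga_2}(y,\hat r(y))\big)&\text{if $(y,\hat r(y))$ is a $\ga_2$-neck and $\hat r(y)\ne h$,}\\\si(y)^k&\text{otherwise.}\end{cases}
\]
We regard $\omega$ as a measure on $\cC$. Let
\[
\cY(r):=\{y\in\cC:\si(y)\le r,\ \rho(y,r')\le\de'^4\text{ for all }r'\in[\si(y),r]\}.
\]

\begin{prop}\label{packing}
For $x\in\cY(r)$ we have $\omega(\cY(r)\cap B^*(x,r))\le Cr^k$.
\end{prop}

\begin{proof}
We use induction on the entropy, as in \cite{JN,CJN}. Say that $(x,r)$ \emph{lies above} $\theta$ if $\cN_{x'}(r^2/\de'^2)\ge\theta$ for all $x'\in B^*(x,r/\de')$. This property passes to $(y,r')$ when $y\in B^*(x,r)$ and $r'\le r/2$.

For the given solution, let $\Phi(\theta)$ be the supremum of $r^{-k}\omega(\cY(r)\cap B^*(x,r))$ over all pairs above $\theta$ with $x\in\cY(r)$. It is finite, because $\cC$ is finite, and it is zero for $\theta>0$. All pairs lie above $-Y$. So it suffices to prove that
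\begin{equation}\label{recursion}
\Phi(\theta)\le\tfrac12\Phi(\theta)+C\Phi(\theta+\de')+C .
\end{equation}
Let $(x,r)$ lie above $\theta$, with $x\in\cY(r)$. By (F5) and (F6), the number of $y\in\cC\cap B^*(x,r)$ with $cr\le\si(y)\le r$ is at most $C(c)$. We use this without further comment.

\smallskip\emph{Case 1: $(x,r)$ is not a $\de$-neck of level $\theta$.}
We claim that, for small $\de'$, the set
\[
P:=\{x'\in B^*(x,2r):\cN_{x'}(\de'^2r^2)\le\theta+\de'\}
\]
is covered by $C(n)\eta^{1-k}$ balls of $d^*$-radius $\eta r$. If not, let $\de'\to0$ and apply Proposition \ref{compact}. The limit is not $\R^n$, since $\si(x)\le r$. Points of $P$ converge to points of constant entropy $\lim\theta$, and so to points of $\R^m\times\{\text{vertex}\}$. If $m=k$, the pairs $(x,r)$ are eventually $\de$-necks of level $\theta$. If $m<k$, the covering eventually exists. This proves the claim.

Let $r''\in(\de'^2r/2,\de'^2r]$ and $\de'\le\eta\le\frac18$. Points with $\si>r''$ contribute at most $Cr^k$. Of the other points, those within distance $\eta r$ of $P$ are covered by $C(n)\eta^{1-k}$ balls of radius $4\eta r$ centred at such points. The remaining points $y$ are covered by $C$ balls $B^*(y,r'')$, and these pairs $(y,r'')$ lie above $\theta+\de'$. Hence
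\begin{equation}\label{case1}
r^{-k}\omega(\cY(r)\cap B^*(x,r))\le C(n)\eta\,\Phi(\theta)+C\Phi(\theta+\de')+C .
\end{equation}
We choose $\eta$ with $C_0C(n)\eta\le\frac14$, where $C_0\ge1$ is the constant in \eqref{content} below.

\smallskip\emph{Case 2: $(x,r)$ is a $\de$-neck of level $\theta$.}
Rescale so that this radius is $1$, and put $\cY_0:=\cY(1)\cap B^*(x,1)$. Take $u$ from Lemma \ref{neckgeom}(iii), with a parameter which tends to infinity as $\de\to0$. For $y\in\cY_0$, let $r_y$ be the largest $r\le\frac12$ for which one of the following holds:
\begin{itemize}
\item[(a)] $r<A\si(y)$;
\item[(b)] $(y,r)$ is not a $\de$-neck of level $\theta$;
\item[(c)] $\sum_{r<r'\le1/2}\cE_{\ga_1}(y,r')>\ep$.
\end{itemize}
The \emph{type} of $y$ is the first of these conditions which holds for $r=r_y$. Pairs $(y,r)$ with $r_y<r\le\frac12$ are called \emph{good}.

\smallskip\emph{Step 1: $u$ is a coordinate map for all good pairs.}
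Let $(y,r)$ be good, and assume the claim at the larger scales. Summing Proposition \ref{hessian} over these scales, we get
\[
\sum_{r<r'\le1/2}H(y,r')\le\sum_{1\le r'\le L}H(y,r')+2\ga_1^{-1}\Big(\ep+C(\ga_1)\big(\cN_y(\ga_1^2r^2)-\theta\big)\Big).
\]
The first term on the right tends to zero with $\de$, by \eqref{GH}. Since $\si(y)\le r/A$, Proposition \ref{compact} shows that $\cN_y(\ga_1^2r^2)-\theta\to0$ as $A\to\infty$ and $\de\to0$. So we can fix $\ep$ and $A$ such that the left hand side is at most $\frac18$ for all small $\de$. By \eqref{GH}, $|G(y,r)-I|\le\frac12$.

\smallskip\emph{Step 2: packing.}
Let $(y,r)$ be good and let $y'\in\cY_0$. Apply Lemma \ref{neckgeom}(ii) at the smallest scale $r'\ge r$ with $d^*(y,y')<Dr'$. This gives
\begin{equation}\label{bilip}
d^*(y,y')\le2C_1\big(|u(y)-u(y')|+\si(y)+\si(y')\big)+2r/D .
\end{equation}
Consider the points of type (b), or those of type (c). Select among them greedily, in order of decreasing $r_y$. This gives a subset $\mathcal Z$ with $d^*(y,y')\ge\max(r_y,r_{y'})$ for distinct $y,y'\in\mathcal Z$, such that the sets $\cY(r_y)\cap B^*(y,r_y)$, $y\in\mathcal Z$, cover all points of that type.

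By doubling, only boundedly many $y\in\mathcal Z$ have $r_y=\frac12$. For the others, \eqref{bilip} with $r=2r_y$ gives $|u(y)-u(y')|\ge\max(r_y,r_{y'})/4C_1$. Comparing volumes in $\R^k$, we find $C_0=C_0(n,Y)$ such that
\begin{equation}\label{content}
\sum\{r_y^k:y\in\mathcal Z\cap B^*(x',r),\ r_y\le r\}\le C_0r^k\qquad(x'\in M,\ r\le1).
\end{equation}

\emph{Step 3: the total drop of the entropy.}
Let $\ga\in\{\ga_1,\ga_2\}$. Let $\mathcal G$ be a family of good pairs in which distinct points with the same radius $r$ have $d^*$-distance at least $r$. We claim that
\begin{equation}\label{carleson}
\sum_{(y,r)\in\mathcal G}r^k\cE_\ga(y,r)\le C(\ga)\,\de .
\end{equation}

For each pair choose $x'\in B^*(y,r/\ga)$ with $\si(x')\le\ga^2r$ such that $e_\ga(\cdot,r)\ge\frac12\cE_\ga(y,r)$ on $B':=B^*(x',\ga r)$. Put
\[
\beta:=\inf_{B'}\cN_{\cdot}(\ga^2r^2),\qquad I:=\big(\beta-\tfrac12\cE_\ga(y,r),\,\beta\big).
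\]
For $\vartheta\in I$ we have
\begin{equation}\label{cross}
\cN_\cdot(\ga^2r^2)>\vartheta\text{ on all of }B',\qquad\cN_\cdot(\ga^{-2}r^2)<\vartheta\text{ somewhere in }B'.
\end{equation}
By Lemma \ref{neckgeom}(i), $B'$ meets the image of $\iota$ if $D$ is large. Hence $I\subseteq[\theta,\theta+\de]$. To the pair we assign the box
\[
B_{\R^k}\big(u(x'),\ga r/16C_1\big)\times I\ \subseteq\ B_{\R^k}\big(u(x),C(\ga)\big)\times[\theta,\theta+\de].
\]
Its measure is $c(\ga)r^k\cE_\ga(y,r)$. So it suffices to show that these boxes have overlap at most $C(\ga)$.

Suppose that the boxes of $(y_1,r_1)$ and $(y_2,r_2)$ meet, with $r_2\le r_1$. Then $|u(y_1)-u(y_2)|\le C(\ga)r_1$. By \eqref{bilip}, $d^*(y_1,y_2)\le C(\ga)r_1$, which is less than $Dr_1$ if $D$ is large.

Suppose in addition that $r_2\le c(\ga)r_1$, with $c(\ga)\le\ga^2/4$ small. Then Lemma \ref{neckgeom}(ii) gives
\[
d^*(y_2,x_1')\le C_1\Big(\frac{\ga r_1}{8C_1}+\frac{\sqrt k\,r_2}\ga+r_2+\ga^2r_1\Big)+\frac{r_1}D\le\frac{\ga r_1}2 .
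\]
So $B_2'\subseteq B_1'$ and $r_2/\ga\le\ga r_1$. This contradicts \eqref{cross} and the monotonicity of $\cN$. Thus pairs whose boxes meet have comparable radii, and their distance is bounded by a multiple of these radii. By doubling the overlap is bounded, and \eqref{carleson} follows.

\smallskip\emph{Step 4: summation.}
For each $r$, given a set of points $y$ with $(y,r)$ good, we select an $r$-separated subset greedily, in order of decreasing $\cE_\ga(y,r)$. Every point of the set is then within distance $r$ of a selected point whose $\cE_\ga$ is at least as large. The selected pairs satisfy \eqref{carleson}.

Consider first the points of type (a). Boundedly many have $r_y=\frac12$. For the others, $\hat r(y)=2r_y$ and $(y,\hat r(y))$ is good. Those with $\hat r(y)\ne h$ have total weight at most $C$, by the selection above with $\ga=\ga_2$. By \eqref{bilip}, an $h$-separated set of points with $\hat r(y)=h$ has at most $Ch^{-k}$ elements. So these points also have total weight at most $C$.

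By \eqref{case1} and \eqref{content}, the points of type (b) have total weight at most $\frac14\Phi(\theta)+C\Phi(\theta+\de')+C$.

For type (c), apply the selection with $\ga=\ga_1$ to the sets $\{y\in\mathcal Z:r_y<r\}$. By \eqref{content} and \eqref{carleson},
\[
\ep\sum_{y\in\mathcal Z}r_y^k\le\sum_{r\le1/2}\ \sum_{y\in\mathcal Z,\ r_y<r}r_y^k\,\cE_{\ga_1}(y,r)\le C_0C(\ga_1)\de .
\]
For small $\de$ we get $\sum_{\mathcal Z}r_y^k\le\frac14$. So these points have total weight at most $\frac14\Phi(\theta)$. This proves \eqref{recursion}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Write $U_s=B_{g(0)}(U,s)$ and $\mathcal I=\int_{U_1}\Sb^2\,dV_{g(0)}$. It suffices to bound the left hand side in the theorem by $C\mathcal I$. We first show that
\begin{equation}\label{total}
\omega(\cC\cap U_{1/2})\le C\mathcal I .
\end{equation}

For $y\in\cC\cap U_{1/2}$, let $\bar r(y)$ be the smallest $r\ge\si(y)$ with $\rho(y,r)>\de'^4$. If $\bar r(y)<2\si(y)$, then $\omega(y)\le\si(y)^k\le C\int_{B(y,\si(y)/100)}\Sb^2$, and these balls are disjoint.

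Otherwise $\bar r(y)=2r$ with $y\in\cY(r)$ and $r\le\de'^2$. For each $r$, take a maximal $r$-separated subset of these points. By Proposition \ref{packing}, each of its elements $y$ accounts for weight at most $Cr^k$.

Apply Lemma \ref{regular} at all scales between $\si(y)$ and $r$, starting from $y$ itself, and sum the resulting geometric series of distances. This gives $y'\in B^*(y,r)$ with $\si(y')\ge c_*r$ and $d_{g(0)}(y,y')\le Cr$. For small $\de'$, the ball $B(y',c_*r)$ lies in $U_1\cap B^*(y,2r)$. It has volume at least $cr^n$, and $\Sb\ge cr^{-2}$ on it. For fixed $r$ these balls have bounded overlap, by doubling. The total weight of the points in question is therefore at most
\[
C\sum_rr^{-4}\,\Vol\big(U_1\cap\{\Sb\ge cr^{-2}\}\big)\le C\mathcal I .
\]
This proves \eqref{total}.

\smallskip\emph{The volume estimate.}
By \eqref{total}, for every power of two $h$ we have
\[
\sum\{\si(y)^n:y\in\cC\cap U_{1/2},\ \hat r(y)=h\}\le Ch^4\mathcal I .
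\]
For $h_0<\frac1{10}$, the set $U\cap\{r_{\Rm}\le h_0\}$ is covered by balls $B(y,\si(y)/10)$ with $y\in\cC\cap U_{1/2}$ and $\si(y)\le2h_0$. Summing over $h\le4Ah_0$ bounds its volume by $Ch_0^4\mathcal I$. For $h_0\ge\frac1{10}$ this bound is trivial.

\smallskip\emph{The $L^2$ estimate.}
We have
\[
\int_U|\Rm|^2\le C\sum_{y\in\cC\cap U_{1/10}}\si(y)^ka(y)^2 .
\]
For each such $y$, let $y^*\in\cC$ maximise $\Lambda^{-\dist(y,\cdot)}a(\cdot)$. Then $y^*$ is dominant, and $a(y)\le\Lambda^{-j}a(y^*)$, where $j=\dist(y,y^*)$.

If $y^*\notin U_{1/2}$, then $\frac25\le d_{g(0)}(y,y^*)\le3^j\si(y)$, and so $a(y)\le9^{-j}\le C\si(y)^2$. These points contribute at most $C\sum\si(y)^n\le C\Vol(U_1)\le C\mathcal I$.

For fixed $y^*\in U_{1/2}$, the choice of $\Lambda$ gives
\[
\sum_y\si(y)^k\Lambda^{-2\dist(y,y^*)}\le\si(y^*)^k\sum_{j\ge0}(3^kD_0\Lambda^{-2})^j\le2\si(y^*)^k .
\]
By Proposition \ref{curv} and the definition of $\omega$, a dominant point $y^*$ satisfies
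\[
\si(y^*)^ka(y^*)^2\le C\omega(y^*)+C\si(y^*)^k\rho(y^*,\si(y^*))^2\le C\omega(y^*)+C\int_{B(y^*,\si(y^*)/100)}\Sb^2 .
\]
Summing over $y^*$ and using \eqref{total}, we obtain $\int_U|\Rm|^2\le C\mathcal I$.
\end{proof}

\section{Appendix A}

\begin{proof}[Proof of Proposition \ref{compact}]
Choose $z_i\in B^*(x_i,1)$ with $\Sb(z_i,0)\to0$. By \eqref{Rid}, $\iint|\Ric|^2d\nu_{z_i}dt\to0$.

We quote the following from \cite{B2} and \cite[Theorems 2.3--2.6, 2.10, 2.11, 2.16, 2.18, 15.60]{B3}. A subsequence of the solutions, based at $z_i$, $\mathbb F$-converges to a static flow $X\times(-\infty,0)$, with $X$ as in (a). The convergence is smooth on $\cR\times(-\infty,0)$, and distances, heat kernels and entropies converge. The heat flow of the limit is that of $\cR$, and it preserves constants. A point is regular if and only if its entropy tends to zero at small scales, and if and only if its tangent cones are Euclidean. Finally, $X$ is a metric cone about every point of constant entropy.

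By (F5), the smooth convergence extends to time $0$. This gives (a).

\smallskip(b) We first show that $W_1(\nu_{y_i;t},\nu_{z_i;t})$ is bounded for every $t<0$. By hypothesis this holds for some $t_1<0$, and hence for all earlier times. Let $w_i$ be the heat solution which starts at time $t_1-1$ from a fixed nonzero function $0\le w\in C_c^\infty(\cR)$. By \eqref{transfer}, $w_i(y_i,0)\ge c$.

Since $\Sc\ge-o(1)$, we have $\int w_i\,dV_{g_i(t)}\le\int w+o(1)$. The heat flow of $\cR$ is symmetric and preserves constants, so the limit of $w_i$ has integral $\int w$. Hence the integral of $w_i(\cdot,t)$ outside a large compact subset of $\cR$ is as small as we please.

Now $\int w_iK_{y_i}\,dV_{g_i(t)}\ge c$ and $K_{y_i}(\cdot,t)\le C(t)$. So $\nu_{y_i;t}$ gives definite mass to a fixed compact subset of $\cR$. By (F3), this bounds the $W_1$-distance.

By the compactness of conjugate heat flows \cite[\S6]{B2}, $\nu_{y_i}$ subconverges to a conjugate heat flow $(\mu_t)_{t<0}$ on $X$, with variance at most $C|t|$.

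Perelman's lower bound for the heat kernel \cite{Per}, applied along constant curves in $\cR$, shows that the heat kernel of $X$ is at least $(4\pi\tau)^{-n/2}$ on the diagonal. By (F3), it therefore lies within $W_1$-distance $C\sqrt\tau$ of its base point. It follows that $\mu_t$ converges to a Dirac measure $\de_y$ as $t\nearrow0$, and that $\mu_t$ is the heat kernel based at $y$.

For a cutoff function $\chi$ supported in $\cR$ we have $|\chi(y_i)-\int\chi\,d\nu_{y_i;t}|\le C|t|$. So the two notions of convergence agree at regular points. By a diagonal argument, every point of $X$ is a limit. The bounds in (F3) give the uniform integrability needed for $\cN$, $W_1$ and $d^*$ to converge. The statements about $\si$ then follow from (F5).

\smallskip(c) By the cone splitting principle (see \cite{CN}), $X=\R^m\times C(Z)$, where $\R^m\times\{\text{vertex}\}$ is the set of all points about which $X$ is a cone. Isometries preserve $\cR$ and the entropy, so all these points have the same constant entropy. They are singular because $X\ne\R^n$. Hence $m\le k$. The heat kernels based at two of them differ by a translation, so $d^*=d_X$ there.

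Let $m=k$. Any other singular point would produce a singular set of dimension $k+1$, by translation and dilation. So $Z$ is a closed connected three-manifold with $\Ric=2g$, that is, $Z=S^3/\Gamma$. The entropy at the vertex is $-\log|\Gamma|\ge-Y$.

\smallskip(d) The manifold $\cR$ is locally the product of $\R^{n-3}$ and a Ricci flat three-manifold. So it is flat.

The flow of a parallel field is a local isometry where it is defined. The $\ep$-neighbourhood of the singular set locally has volume $o(\ep^2)$. By Fubini's theorem, almost every short geodesic segment therefore flows for all times without meeting the singular set. Hence the flow extends to a group of isometries of $X$.

The potentials of the $k+1$ fields form a Lipschitz map $X\to\R^{k+1}$, which maps each orbit onto $\R^{k+1}$. Since the singular set has dimension at most $k$, it is empty. Thus $X$ is a complete flat manifold whose entropy is bounded at all scales, and so $X=\R^n$.
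\end{proof}

\end{document}
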